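\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\bB}{\mathbb B}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}

\title{Conjugate varieties and 1-forms without zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension at least five, we construct a smooth projective variety over a number field that fibers over the circle for one complex embedding of the field, but not for another. Hence no algebraic condition, and no invariant of the \'etale homotopy type, characterizes the projective varieties that carry a closed real one-form without zeros. For the second embedding, we obtain Aomoto complexes that are exact for all semisimple local systems over all fields, although every closed real one-form has a zero.
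\end{abstract}

\maketitle

\section{Introduction}

Kotschick \cite{K} asked whether a compact K\"ahler manifold $X$ that fibers over the circle must carry a holomorphic one-form without zeros. The work on this question led Corr\^ea, Koll\'ar, Schreieder and Wang \cite{CKSW} to compare six properties of $X$.
\begin{enumerate}[leftmargin=4em]
\item[$(1^{\rm hol})$] There is a holomorphic submersion from $X$ to a nonzero abelian variety.
\item[$(2^{\rm hol})$] Some holomorphic one-form on $X$ vanishes nowhere.
\item[$(3^{\rm hol})$] For some holomorphic one-form $\omega$, the Aomoto complex
\begin{equation}\label{eq:Aomoto}
0\to H^0(X,V)\xrightarrow{\wedge\omega}H^1(X,V)\xrightarrow{\wedge\omega}H^2(X,V)\xrightarrow{\wedge\omega}\cdots
\end{equation}
is exact for all semisimple complex local systems $V$ of finite rank.
\item[$(1^{\rm top})$] $X$ is a $C^\infty$-fiber bundle over the circle.
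\item[$(2^{\rm top})$] Some closed real one-form on $X$ vanishes nowhere.
\item[$(3^{\rm top})$] The condition in $(3^{\rm hol})$ holds for some class $\omega\in H^1(X,\C)$.
\end{enumerate}
Their main result \cite[Theorem~1]{CKSW} is that
\[
(1^{\rm hol})\Longrightarrow(2^{\rm hol})\Longrightarrow(1^{\rm top})\Longleftrightarrow(2^{\rm top})\Longrightarrow(3^{\rm top})\Longleftrightarrow(3^{\rm hol}),
\]
and that the three one-way implications are strict. The last five properties are equivalent in dimension at most three \cite{S,HS,P}. There are projective fivefolds that satisfy $(2^{\rm top})$ but not $(2^{\rm hol})$ \cite{invisible}, and projective fivefolds that satisfy $(3^{\rm hol})$ but not $(2^{\rm top})$ \cite[Theorem~3]{CKSW}; see also \cite{SW}.

These examples leave room for a corrected criterion. The fivefold of \cite{CKSW} fails to fiber because of $2$-torsion, and this is visible in \'etale cohomology with finite coefficients. One could therefore hope that $(2^{\rm top})$ is equivalent to some algebraic property lying between $(2^{\rm hol})$ and $(3^{\rm hol})$. We show that there is no such property. For a complex variety $X$ and $\sigma\in\Aut(\C)$, let $X^\sigma$ denote the conjugate variety, obtained by applying $\sigma$ to the coefficients of the equations of $X$.

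\begin{theorem}\label{thm:main}
For every $n\geq5$ there are a smooth complex projective variety $X$ of dimension $n$ and a morphism $h\colon X\to E$ to an elliptic curve, both defined over $\overline\Q$, and an automorphism $\sigma\in\Aut(\C)$, with the following properties.
\begin{enumerate}[(i)]
\item $X$ is a $C^\infty$-fiber bundle over the circle.\label{item:fibers}
\item Every closed real one-form on $X^\sigma$ has a zero. In fact, no connected finite \'etale cover of $X^\sigma$ is homotopy equivalent to a closed manifold that fibers over the circle.\label{item:not}
\item For every field $k$, every semisimple $k$-local system $V$ of finite rank on $X^\sigma$ and every nonzero $\alpha\in H^1(E^\sigma,k)$, the Aomoto complex $(H^*(X^\sigma,V),\wedge(h^\sigma)^*\alpha)$ is exact.\label{item:exact}
\end{enumerate}
\end{theorem}

The varieties $X$ and $X^\sigma$ are isomorphic as schemes. So if a conjugation-invariant condition is necessary for fibering over the circle, then $X^\sigma$ shows that it is not sufficient. If it is sufficient, then $X$ shows that it is not necessary. By the next corollary, this applies to $(3^{\rm hol})$ and to $(2^{\rm hol})$. The strictness of both implications adjacent to $(1^{\rm top})\Leftrightarrow(2^{\rm top})$ is thus a special case of Theorem~\ref{thm:main}, with no loss in the dimension.

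\begin{corollary}\label{cor:six}
For smooth complex projective varieties, Properties $(1^{\rm hol})$, $(2^{\rm hol})$, $(3^{\rm hol})$ and $(3^{\rm top})$ are invariant under conjugation. Properties $(1^{\rm top})$ and $(2^{\rm top})$ are invariant in dimension at most three, and are not invariant in any dimension $n\geq5$.
\end{corollary}

\begin{remark}
By \cite{AM}, the manifolds $X$ and $X^\sigma$ have the same profinite homotopy type. In contrast, fibering of a compact $3$-manifold can be recognized from the profinite completion of its fundamental group \cite{JZ}.
\end{remark}

\begin{remark}
We do not settle dimension four. An example there would be a four-dimensional counterexample to the implication $(2^{\rm top})\Rightarrow(2^{\rm hol})$, and we know of none. Also, the example of \cite{CKSW} has $b_1=2$, while we do not control $b_1(X)$.
\end{remark}

Theorem~\ref{thm:main} is deduced from the following statement about surfaces.

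\begin{theorem}\label{thm:surface}
There are a smooth projective surface $Z$ and an elliptic curve $F\subset Z$, both defined over $\overline\Q$, and an automorphism $\sigma\in\Aut(\C)$, such that
\begin{enumerate}[(i)]
\item $\pi_1(Z)$ is a torsion-free cocompact lattice in $\mathrm{PU}(2,1)$, and $\pi_1(F)\to\pi_1(Z)$ is trivial;
\item the image of $\pi_1(F^\sigma)\to\pi_1(Z^\sigma)$ has order three.
\end{enumerate}
\end{theorem}

Conjugate varieties with different fundamental groups go back to Serre \cite{Serre64}; see \cite{MS} for locally symmetric examples. Theorem~\ref{thm:surface} forces $\pi_1(Z^\sigma)$ not to be residually finite. Projective groups of this kind were first found by Toledo \cite{Toledo}, and Hu and Wu \cite{HW} have recently constructed infinite ones with trivial profinite completion. Our proof does not use these results. It starts from a triangle of curves on a ball quotient whose angles are $\pi/5$. After conjugation the angles become $2\pi/5$, which is too large for a triangle in the ball.

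To pass from $Z$ to $X$ we use the homology fiber bundle of Corr\^ea and Koll\'ar \cite{CK} and the blow-up construction of \cite{SW,invisible}. The vanishing cycles of $h$ form local systems on copies of $F$, and these have no integral cohomology. On $X^\sigma$ they acquire cohomology after twisting by a suitable local system, which necessarily has infinite rank.

Section~\ref{sec:resonance} proves that $(3^{\rm top})$ is invariant under conjugation. Section~\ref{sec:surface} proves Theorem~\ref{thm:surface}. Section~\ref{sec:example} constructs $X$ and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:six}.

\section{Resonance varieties and conjugation}\label{sec:resonance}

Let $X$ be a smooth complex projective variety and let $V$ be a semisimple complex local system of finite rank. Let $R(X,V)\subset H^1(X,\C)$ be the set of classes for which \eqref{eq:Aomoto} is not exact. Let $\Sigma(X,V)$ be the Zariski closed set of rank-one local systems $L$ with $H^*(X,V\otimes L)\neq0$. By \cite[Theorem~6]{CKSW}, $R(X,V)$ is a finite union of sub-Hodge structures. By \cite[Theorem~1.4]{BW}, the exponential map identifies its germ at $0$ with the germ of $\Sigma(X,V)$ at the trivial local system.

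\begin{proposition}\label{prop:three}
If $X$ satisfies $(3^{\rm top})$, then so does $X^\sigma$ for every $\sigma\in\Aut(\C)$.
\end{proposition}

\begin{proof}
There are only countably many sub-Hodge structures, so $(3^{\rm top})$ holds if and only if $R(X,V)\neq H^1(X,\C)$ for every semisimple $V$. Torsion points are Zariski dense in the identity component of the character group. Hence $(3^{\rm top})$ is equivalent to the following condition: for every semisimple $V$ there is a character $L$ of finite order, trivial on the torsion subgroup of $H_1(X,\Z)$, with $H^*(X,V\otimes L)=0$. These characters depend only on the \'etale fundamental group, which is the same for $X$ and $X^\sigma$.

Let $V'$ be a semisimple local system of rank $r$ on $X^\sigma$. Its monodromy matrices have entries in a finitely generated subring of $\C$, and such a ring embeds into $\Z_\ell$ for some prime $\ell$ \cite{Cassels}. Extend the embedding to an isomorphism $\C\cong\overline\Q_\ell$. The monodromy now lies in $\mathrm{GL}_r(\Z_\ell)$, so $V'$ defines a lisse sheaf on the scheme $X^\sigma\cong X$, and hence a local system $V$ on $X$. The two monodromy groups have the same Zariski closure, so $V$ is semisimple. Choose $L$ for $V$ as above, and let $L'$ be the corresponding character on $X^\sigma$. Artin's comparison theorem gives $H^*(X^\sigma,V'\otimes L')\cong H^*(X,V\otimes L)=0$.
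\end{proof}

\section{Elliptic curves on conjugate surfaces}\label{sec:surface}

This section contains the proof of Theorem~\ref{thm:surface}. Fix $\sigma\in\Aut(\C)$ with $\sigma(\sqrt5)=-\sqrt5$. Let $\bB$ be the complex $2$-ball with its Bergman metric, scaled to have sectional curvature at most $-1$. A \emph{line} in $\bB$ is a nonempty intersection of $\bB$ with a complex affine line. Lines are totally geodesic. We will need a standard fact about long polygons.

\begin{lemma}\label{lem:polygon}
There is $\lambda>0$ such that $\bB$ contains no closed geodesic polygon with all sides longer than $\lambda$ and all angles at least $2\pi/5$.
\end{lemma}

\begin{proof}
Choose $\lambda$ so that every triangle $xyz$ in the real hyperbolic plane with $|yz|>\lambda$ and angle at least $\pi/5$ at $y$ has angle less than $\pi/5$ at $z$. Angles of a triangle in $\bB$ are at most those of its comparison triangle, so the same statement holds in $\bB$.

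Let $y_0,y_1,\dots$ be the vertices of a broken geodesic with sides and angles as in the lemma. We claim that $y_j\neq y_0$ and $\angle_{y_j}(y_0,y_{j-1})<\pi/5$ for all $j\geq1$. This is clear for $j=1$. If it holds for $j$, then $\angle_{y_j}(y_0,y_{j+1})>\pi/5$. Thus $y_{j+1}\neq y_0$, and the triangle $y_0y_jy_{j+1}$ gives the claim for $j+1$. So the broken geodesic does not close up.
\end{proof}

\subsection{A triangle of curves on a ball quotient}
Put $\varphi=2\cos(\pi/5)=(1+\sqrt5)/2$, and let $\zeta_5$ be a primitive fifth root of unity. Consider the hermitian form on $\Z[\zeta_5]^3$ given in the standard basis by
\[
\langle e_i,e_i\rangle=2,\qquad\langle e_i,e_j\rangle=-\varphi\quad(i\neq j).
\]
Its matrix has eigenvalues $2+\varphi$, $2+\varphi$ and $2-2\varphi$. So the form has signature $(2,1)$, and it becomes positive definite when $\varphi$ is replaced by $\sigma(\varphi)=-2\cos(2\pi/5)$. By \cite{BHC}, the image $\Gamma\subset\mathrm{PU}(2,1)$ of its unitary group over $\Z[\zeta_5]$ is a cocompact lattice. We identify $\bB$ with the set of negative points in $\bP^2$.

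The group $\Gamma$ contains the cyclic permutation $\tau$ of the basis and the three involutions
\[
r_i(v)=v-\langle v,e_i\rangle e_i.
\]
We use the homogeneous coordinates $z_i=\langle v,e_i\rangle$. The vector $e_1+e_2+e_3$ is negative, so $\bB$ is a convex domain in the affine chart $z_1+z_2+z_3=1$. The fixed locus of $r_i$ in $\bB$ is the line $H_i=\{z_i=0\}$. The span of $e_i$ and $e_j$ is positive definite, so $H_i$ and $H_j$ meet in a point $x_{ij}\in\bB$. By convexity, $\bB$ contains the real triangle
\[
\triangle=\{(z_1,z_2,z_3)\in\R_{\geq0}^3\mid z_1+z_2+z_3=1\}
\]
with vertices $x_{12},x_{23},x_{31}$. As a representation of $\langle r_i,r_j\rangle$, the tangent space at $x_{ij}$ is the span of $e_i$ and $e_j$. Therefore
\begin{equation}\label{eq:trace}
\operatorname{tr}\bigl(r_ir_j\mid T_{x_{ij}}\bB\bigr)=\varphi^2-2.
\end{equation}
Fix an open metric ball $U\supset\triangle$, with center $o$ and radius $\rho$.

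Let $\Gamma_0\subset\Gamma$ be a torsion-free normal subgroup of finite index, and put $M=\bB/\Gamma_0$. This smooth projective surface is rigid \cite{CV}, hence defined over $\overline\Q$. The conjugate surface $M^\sigma$ again has ample canonical bundle and satisfies $c_1^2=3c_2$. By Yau's theorem \cite{Yau}, its universal cover is $\bB$. We give $M^\sigma$ the induced metric, for which all automorphisms are isometries.

\begin{lemma}\label{lem:level}
We can choose $\Gamma_0$ so that the following hold.
\begin{enumerate}[(a)]
\item Every loop in $M^\sigma$ of length at most $3\lambda$ is null-homotopic.\label{item:a}
\item Every nontrivial element of $\Gamma_0$ moves $o$ by more than $4\rho$.\label{item:b}
\item The involutions $r_1,r_2,r_3$ have no common fixed point on $M$.\label{item:c}
\end{enumerate}
\end{lemma}

\begin{proof}
Each condition is preserved when $\Gamma_0$ is made smaller, so we may treat them separately. Start with any $\Gamma_0$. The lattice $\pi_1(M^\sigma)$ is residually finite, and only finitely many of its conjugacy classes are represented by loops of length at most $3\lambda$. So some finite \'etale cover of $M^\sigma$ satisfies \ref{item:a}. This cover is the conjugate of a finite \'etale cover of $M$, and we pass to the normal core of the corresponding subgroup of $\Gamma$.

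Condition \ref{item:b} excludes finitely many elements of the residually finite group $\Gamma$. For \ref{item:c}, note that $\langle r_1,r_2,r_3\rangle$ has no fixed point in $\bB$, hence is infinite. Its image in $\Gamma/\Gamma_0$ can therefore be made arbitrarily large. On the other hand, the stabilizer in $\Gamma/\Gamma_0$ of a point of $M$ is isomorphic to the stabilizer in $\Gamma$ of a point of $\bB$, and these have bounded order by cocompactness.
\end{proof}

Fix such a $\Gamma_0$, and let $D_i\subset M$ be the image of $H_i$. It is a component of the fixed locus of $r_i$ on $M$, hence a smooth projective curve. We claim that
\begin{equation}\label{eq:clean}
\text{the preimage of $D_i$ in $\bB$ meets $U$ exactly in $H_i\cap U$.}
\end{equation}
Indeed, suppose that $\gamma\in\Gamma_0$ and that $\gamma H_i$ meets $U$. Both $\gamma r_i\gamma^{-1}$ and $r_i$ move $o$ by less than $2\rho$. Their product lies in $\Gamma_0$, so it is trivial by \ref{item:b}. Thus $\gamma H_i=H_i$.

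In particular, the three curves $D_i$ are distinct. Distinct lines meet transversally, so \ref{item:c} shows that $D=D_1+D_2+D_3$ has simple normal crossings. We keep the notation $x_{ij}$ for the images in $M$ of the three vertices, and call them the \emph{marked points}. The divisor $D$ may have other double points. All these data are defined over $\overline\Q$, since $\Aut(M)$ is finite.

\subsection{The conjugate triangle}
Each $D_i^\sigma$ is a component of the fixed locus of the isometry $r_i^\sigma$. So the preimage $\widetilde D$ of $D^\sigma$ in the universal cover $\bB$ of $M^\sigma$ is a locally finite union of lines. Let $\mathcal G$ be the following graph. Its vertices are the lines of $\widetilde D$. Its edges are the points of $\bB$ above the marked points $x_{ij}^\sigma$, and each edge joins the two lines that pass through it.

\begin{lemma}\label{lem:forest}
The graph $\mathcal G$ has no cycles.
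\end{lemma}

\begin{proof}
Consider two unitary reflections of order two of $\C^2$, whose fixed lines are spanned by unit vectors $u$ and $v$. Their product has trace $4|\langle u,v\rangle|^2-2$. By \eqref{eq:trace}, the trace of $r_i^\sigma r_j^\sigma$ on the tangent space of $M^\sigma$ at $x_{ij}^\sigma$ is $\sigma(\varphi)^2-2$. Hence unit tangent vectors $u$ to $D_i^\sigma$ and $v$ to $D_j^\sigma$ at this point satisfy $|\langle u,v\rangle|=\cos(2\pi/5)$. So the Riemannian angle between any two such vectors is at least $2\pi/5$.

Let $d$ be the distance, measured inside $D_i^\sigma$, between the two marked points on this curve. It does not depend on $i$, because the isometry $\tau^\sigma$ permutes the curves and the marked points cyclically. Three shortest arcs form a loop of length $3d$. If $d\leq\lambda$, then by Lemma~\ref{lem:level}\ref{item:a} this loop lifts to a geodesic triangle in $\bB$. Its angle sum is at least $6\pi/5$, which is impossible in nonpositive curvature. Thus $d>\lambda$.

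A cycle in $\mathcal G$ gives a closed geodesic polygon in $\bB$. Its corners are the edges of the cycle, and its sides lie on the lines of the cycle. All its angles are at least $2\pi/5$. Each side projects either to an arc in some $D_i^\sigma$ joining the two marked points, or to a loop that is not null-homotopic in $M^\sigma$. In both cases it is longer than $\lambda$. This contradicts Lemma~\ref{lem:polygon}.
\end{proof}

\subsection{An orbifold surface}
Let $Y\to M$ be the blow-up of the three marked points, and let $\overline D_i$ be the strict transform of $D_i$. Let $\mathcal Y$ be the orbifold obtained from $Y$ by taking a third root of each of the divisors $\overline D_i$. It is a smooth Deligne--Mumford stack over $\overline\Q$. The group $\pi_1(\mathcal Y)$ is the quotient of $\pi_1(M\setminus D)$ by the normal subgroup generated by
\begin{enumerate}[(R1)]
\item the cubes of the meridians of the $D_i$;
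\item the meridians of the three exceptional curves.
\end{enumerate}
The local fundamental group of $M\setminus D$ at $x_{ij}$ is free abelian on meridians of $D_i$ and $D_j$, and the meridian of the exceptional curve is the product of these two generators. The same description applies to $\mathcal Y^\sigma$.

\begin{proposition}\label{prop:orbifold}
The meridians of the $D_i$ are trivial in $\pi_1(\mathcal Y)$, and so $\pi_1(\mathcal Y)\cong\Gamma_0$. The meridians of the $D_i^\sigma$ have order three in $\pi_1(\mathcal Y^\sigma)$.
\end{proposition}

\begin{proof}
By \eqref{eq:clean}, the set $U\setminus(H_1\cup H_2\cup H_3)$ maps into $M\setminus D$. It contains the interior of $\triangle$, which is contractible and which we use as a base point. Let $m_i$ be the loop that approaches the side $z_i=0$ inside $\triangle$ and goes once positively around $H_i$. Its class does not depend on the chosen point of the open side. Near $x_{ij}$, use the coordinates $(z_i,z_j)$. For small $\delta>0$, the loops
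\[
\theta\mapsto(\delta e^{\sqrt{-1}\theta},\delta)\qquad\text{and}\qquad\theta\mapsto(\delta,\delta e^{\sqrt{-1}\theta})
\]
represent $m_i$ and $m_j$. So (R2) gives
\[
m_1m_2=m_2m_3=m_3m_1=1
\]
in $\pi_1(\mathcal Y)$. These relations imply $m_1=m_2=m_3$ and $m_1^2=1$. Together with (R1), this gives $m_i=1$. The meridians normally generate the kernel of $\pi_1(M\setminus D)\to\pi_1(M)$, so the first assertion follows.

For the second assertion, Lemma~\ref{lem:forest} allows us to choose signs $\varepsilon(\ell)=\pm1$ for the lines $\ell\subset\widetilde D$ such that adjacent vertices of $\mathcal G$ have opposite signs. Define a homomorphism
\[
\psi\colon\pi_1(\bB\setminus\widetilde D)\longrightarrow\Z/3,\qquad\gamma\longmapsto\sum_\ell\varepsilon(\ell)\operatorname{lk}(\gamma,\ell),
\]
where $\operatorname{lk}$ is the linking number in $\bB$. The sum is finite, because a compact disc bounded by $\gamma$ meets only finitely many lines.

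The group $\pi_1(\bB\setminus\widetilde D)$ is the kernel of $\pi_1(M^\sigma\setminus D^\sigma)\to\pi_1(M^\sigma)$. So it contains all conjugates of the relators (R1) and (R2). Each such conjugate is freely homotopic in $\bB\setminus\widetilde D$ either to the cube of a meridian of a line, or to a product of meridians of two lines that are adjacent in $\mathcal G$. Hence $\psi$ vanishes on the subgroup generated by these conjugates, which is the kernel of $\pi_1(M^\sigma\setminus D^\sigma)\to\pi_1(\mathcal Y^\sigma)$. But $\psi$ takes the value $\pm1$ on every meridian. So no meridian lies in this kernel.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:surface}}
We replace $\mathcal Y$ by a smooth surface, using a version of the Godeaux--Serre construction \cite{Serre58}. We need the following Lefschetz theorem \cite[Part~II, \S1.2]{GM}. Let $Q^\circ\subset\bP^N$ be a smooth connected locally closed subvariety, let $H$ be any linear subspace of codimension $c$, and let $H_\delta$ be a sufficiently small metric neighborhood of $H$. Then $\pi_i(Q^\circ\cap H_\delta)\to\pi_i(Q^\circ)$ is bijective for $i<\dim Q^\circ-c$.

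\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Let $\mathcal N_i$ be the tautological third root of $\cO(\overline D_i)$ on $\mathcal Y$. The stabilizer of a point of $\mathcal Y$ has one factor $\mu_3$ for each $\overline D_i$ containing the point. This factor acts faithfully on $\mathcal N_i$ and trivially on the other two line bundles. Let $\mathcal P\to\mathcal Y$ be the fiber product of the three bundles
\[
\bP(\cO\oplus\mathcal N_i\oplus\mathcal N_i^{\otimes2}),\qquad i=1,2,3.
\]
This is a smooth stack of dimension eight. Its coarse space $Q$ is projective, because a power of a relatively ample line bundle descends to a line bundle on $Q$ that is ample over $Y$.

A point of $\mathcal P$ has nontrivial stabilizer only if, for some $i$, it lies over $\overline D_i$ and its $i$-th component is one of the three coordinate points of $\bP^2$. This locus has codimension three. Its complement is a smooth open subvariety $Q^\circ\subset Q$. Since the fibers of $\mathcal P\to\mathcal Y$ are simply connected, we have
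\[
\pi_1(Q^\circ)\cong\pi_1(\mathcal P)\cong\pi_1(\mathcal Y).
\]

Choose a $\overline\Q$-point of $\overline D_1\setminus(\overline D_2\cup\overline D_3)$. The reduced fiber of $\mathcal P$ over this point is $[\bP^2/\mu_3]\times\bP^2\times\bP^2$, where $\mu_3$ acts with weights $0,1,2$. The Fermat cubic $C\subset\bP^2$ is invariant and contains no fixed point. Fixing $\overline\Q$-points in the last two factors, we obtain an elliptic curve $F=C/\mu_3\subset Q^\circ$. The map $\pi_1(F)\to\pi_1(\mathcal Y)$ factors through a surjection onto the stabilizer $\mu_3$. So its image is generated by a meridian of $D_1$.

Let $Z\subset Q$ be the intersection of six general hypersurfaces of the same large degree that contain $F$ and are defined over $\overline\Q$. It avoids $Q\setminus Q^\circ$, which has dimension five and is disjoint from $F$. The intersection is transversal away from $F$ by Bertini's theorem. Along $F$, the six equations give general sections of a globally generated twist of the conormal bundle, which has rank seven. Such sections become dependent only in codimension two, hence nowhere on the curve $F$. So $Z$ is a smooth projective surface containing $F$.

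After a Veronese embedding, $Z=Q\cap H$ for a linear subspace $H$ of codimension six, and $Q^\circ\cap H_\delta$ deformation retracts onto $Z$. By the Lefschetz theorem, $Z$ is connected and $\pi_1(Z)\cong\pi_1(\mathcal Y)$. The same argument applies to $F^\sigma\subset Z^\sigma\subset Q^\sigma$. It shows that $\pi_1(Z^\sigma)\cong\pi_1(\mathcal Y^\sigma)$, and that the image of $\pi_1(F^\sigma)$ is generated by a meridian of $D_1^\sigma$. The theorem now follows from Proposition~\ref{prop:orbifold}.
\end{proof}

\begin{corollary}\label{cor:residual}
The image of $\pi_1(F^\sigma)$ lies in every subgroup of finite index of $\pi_1(Z^\sigma)$. It acts trivially in every finite-dimensional representation of $\pi_1(Z^\sigma)$ over a field.
\end{corollary}

\begin{proof}
Every finite \'etale cover of $Z$ splits completely over $F$. This statement is algebraic, so it also holds for $F^\sigma\subset Z^\sigma$. The second assertion follows from the first by Malcev's theorem that finitely generated linear groups are residually finite.
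\end{proof}

\section{One-forms without zeros on conjugate varieties}\label{sec:example}

We now prove Theorem~\ref{thm:main}. In this section, local systems may have infinite rank unless stated otherwise, and we use the same symbol for a local system and its pullbacks.

\subsection{Preliminaries}
Let $b\colon P'\to P$ be the blow-up of a complex manifold along a closed submanifold $i\colon T\hookrightarrow P$ of codimension two. The blow-up formula \cite[Lemma~12]{CKSW} reads
\begin{equation}\label{eq:blowup}
Rb_*\Z_{P'}\cong\Z_P\oplus i_*\Z_T[-2].
\end{equation}

Our obstruction to fibering is the usual vanishing of Novikov cohomology. Let $W$ be a representation of a group $\Pi$ over a field $k$, and let $\xi\colon\Pi\to\Z$ be a homomorphism. We write $W((t))_\xi$ for the $k((t))$-vector space of formal Laurent series with coefficients in $W$, on which $g\in\Pi$ acts as $t^{\xi(g)}g$.

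\begin{lemma}\label{lem:Novikov}
Let $N$ be a closed connected manifold that fibers over the circle. There is a homomorphism $\xi\colon\pi_1(N)\to\Z$ such that $H^*(N,W((t))_\xi)=0$ for every representation $W$ of $\pi_1(N)$.
\end{lemma}

\begin{proof}
Let $\xi$ be induced by the fibration, and let $\Phi$ be a fiber. Since $\Phi$ has the homotopy type of a finite complex, $H^i(\Phi,W((t)))=H^i(\Phi,W)((t))$. The endomorphism of this group in the Wang sequence is $1-t^{\pm1}A$, where $A$ is the monodromy automorphism of $H^i(\Phi,W)$. It is invertible by a geometric series, and the lemma follows.
\end{proof}

\subsection{The Corr\^ea--Koll\'ar threefold}\label{sec:CK}
We recall the example of \cite{CK}, in a global form as in \cite[\S3]{SW}. Let $F$ and $E$ be elliptic curves, and let $\eta$ be a line bundle of order six on $F$. It defines a cyclic \'etale cover $\widetilde F\to F$ of degree six. Let $L$ be a line bundle of degree one on $E$, and let $s\in H^0(E,L^6)$ be a section with six simple zeros. Denote its zero set by $\Delta$, and let $j\colon E\setminus\Delta\hookrightarrow E$ be the inclusion. Put $\mathcal L=\eta\boxtimes L$, and regard $s$ as a section of $\mathcal L^6$. In the bundle of lines over $F\times E$, define
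\[
T=\{y^2z=x^3+sz^3\}\subset\bP(\mathcal L^2\oplus\mathcal L^3\oplus\cO).
\]
The threefold $T$ is smooth because $s$ has simple zeros. The fibers of the projection $q\colon T\to F\times E$ are cuspidal cubics over $F\times\Delta$ and elliptic curves elsewhere. Put $\mathcal R=R^1q_*\Z$.

\begin{lemma}\label{lem:CK}
The sheaf $\mathcal R$ has free stalks, and the following hold.
\begin{enumerate}[(i)]
\item $Rq_*\Z\cong\Z\oplus\mathcal R[-1]\oplus\Z[-2]$.\label{item:split}
\item $R\pr_{E*}(\mathcal R\otimes W)=0$ for every local system $W$ of abelian groups on $E$.\label{item:acyclic}
\item Let $K$ be a field containing $\F_4$, and let $\chi\colon\operatorname{Gal}(\widetilde F/F)\to K^*$ be a character of order three. There is a rank-one $K$-local system $\kappa$ on $E\setminus\Delta$ such that $\chi^{-1}\boxtimes j_!\kappa$ is a direct summand of $\mathcal R\otimes K$.\label{item:summand}
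\end{enumerate}
\end{lemma}

\begin{proof}
The first two items are essentially in \cite[proof of Theorem~3.2]{SW}. The point $[0:1:0]$ defines a section of $q$ through smooth points of the fibers. Its Gysin map $\Z[-2]\to Rq_*\Z$ induces an isomorphism onto $R^2q_*\Z$, and restriction to the section splits $\Z\to Rq_*\Z$. This gives \ref{item:split}.

A cuspidal cubic is homeomorphic to a sphere. So $\mathcal R$ vanishes on $F\times\Delta$, and it is a local system of free groups of rank two on the complement. The pullback of $T$ to $\widetilde F$ is $\widetilde F\times\mathcal E$, where $\mathcal E\to E$ is the elliptic surface $y^2=x^3+s$. A generator of $\operatorname{Gal}(\widetilde F/F)$ acts on $\mathcal E$ by $(x,y)\mapsto(\zeta^2x,\zeta^3y)$, with $\zeta$ a primitive sixth root of unity. This multiplies $dx/y$ by $\zeta^{-1}$. So the induced automorphism $a$ of the first cohomology of a smooth fiber has characteristic polynomial $u^2-u+1$.

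In particular, $a(1-a)=1$. Thus, for $e\in E\setminus\Delta$, the restriction of $\mathcal R\otimes W$ to $F\times\{e\}$ is a $\pi_1(F)$-module on which $1-g$ is invertible for some $g\in\pi_1(F)$. Central elements act trivially on group cohomology, so this module has no cohomology. Proper base change gives \ref{item:acyclic}.

In $K$, the roots of $u^2-u+1$ are the two primitive cube roots of unity. So over $E\setminus\Delta$, the first cohomology of the fibers of $\mathcal E$ with coefficients in $K$ splits into two eigensheaves of rank one. This gives $\mathcal R\otimes K\cong(\chi\boxtimes j_!\kappa')\oplus(\chi^{-1}\boxtimes j_!\kappa)$ and proves \ref{item:summand}.
\end{proof}

\subsection{Construction of the example}\label{sec:construction}
Let $F\subset Z$ and $\sigma$ be as in Theorem~\ref{thm:surface}. The kernel of $\pi_1(F^\sigma)\to\pi_1(Z^\sigma)$ defines a cyclic triple cover of $F^\sigma$. Choose $\eta$ of order six on $F$ so that $\widetilde F^\sigma\to F^\sigma$ factors through this cover. Choose $E$, $L$ and $s$ over $\overline\Q$.

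Write $\eta=\cO_F(p_1-p_2)$ with $p_1,p_2\in F(\overline\Q)$. We replace $Z$ by its blow-up at these two points and $F$ by its strict transform. This does not affect the conclusions of Theorem~\ref{thm:surface}. The difference of the two exceptional curves now defines a line bundle on $Z$ that restricts to $\eta$. So $\mathcal L$ extends to a line bundle $\mathcal M$ on $B=Z\times E$, and $T$ is a submanifold of codimension two in the $\bP^2$-bundle
\[
P=\bP(\mathcal M^2\oplus\mathcal M^3\oplus\cO)\longrightarrow B.
\]
Define
\[
X=\Bl_TP,\qquad\text{with projections}\quad f\colon X\to B\quad\text{and}\quad h\colon X\to E.
\]
Then $X$ is a smooth projective fivefold over $\overline\Q$, the map $h$ is smooth over $E\setminus\Delta$, and $f$ induces an isomorphism $\pi_1(X)\cong\pi_1(Z)\times\pi_1(E)$.

Let $\iota\colon F\times E\hookrightarrow B$ be the inclusion, and let $V$ be any local system on $B$. Combining \eqref{eq:blowup}, the projective bundle formula, Lemma~\ref{lem:CK}\ref{item:split} and the projection formula, we obtain
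\begin{equation}\label{eq:key}
Rf_*V\cong\bigoplus_{r=0}^2V[-2r]\ \oplus\ \bigoplus_{r=1}^2\iota_*\iota^*V[-2r]\ \oplus\ \iota_*(\mathcal R\otimes\iota^*V)[-3].
\end{equation}
The variety $X^\sigma$ arises from the conjugate data by the same construction. So Lemma~\ref{lem:CK} and \eqref{eq:key} apply to it as well.

\subsection{A fibration over the circle}
The next proof adapts the h-cobordism argument of \cite[Proposition~14]{invisible} to fibers that are not simply connected. It uses two results. First, the Whitehead group of the fundamental group of a closed negatively curved manifold vanishes \cite{FJ}. Second, consider a compact smooth h-cobordism of dimension at least six between manifolds with boundary, whose Whitehead torsion is zero. By the relative s-cobordism theorem, any product structure on its side boundary extends to the whole cobordism \cite[Essay~I, \S1]{KS}.

\begin{proposition}\label{prop:fibers}
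The manifold $X$ is a $C^\infty$-fiber bundle over the circle.
\end{proposition}

\begin{proof}
Identify $E$ with $\R^2/\Z^2$ so that $\Delta$ lies in the interior of a square $I\times I$, where $I\subset(0,1)$ is a closed interval. Let $\theta\colon E\to\R/\Z$ be the first coordinate. Put $N=h^{-1}(I\times I)$, and let $X_e$ be the fiber over a boundary point $e$ of the square.

We claim that $X_e\hookrightarrow N$ is a homotopy equivalence. These spaces are blow-ups, along smooth centers, of $\bP^2$-bundles over $Z$ and over $Z\times I\times I$. So the projections to $Z$ identify both fundamental groups with $\pi_1(Z)$. Let $V$ be any local system of abelian groups on $Z$. Since $\pi_1(F)\to\pi_1(Z)$ is trivial, $\iota^*V$ is constant. By Lemma~\ref{lem:CK}\ref{item:acyclic}, the last summand of \eqref{eq:key} has zero direct image on $E$. The direct images of the other summands have constant cohomology sheaves. Hence the sheaves $R^ih_*V$ are constant, and $H^*(N,V)\to H^*(X_e,V)$ is an isomorphism. As this holds for all $V$, the claim follows from Whitehead's theorem.

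Thus $N$ is an h-cobordism of real dimension ten between the preimages of the two vertical sides of the square. Over the horizontal sides, Ehresmann's theorem gives a product structure whose projection to $I$ is $\theta\circ h$. The Whitehead group of $\pi_1(N)\cong\pi_1(Z)$ vanishes, because this is the fundamental group of a smooth compact ball quotient. So the product structure extends over $N$. After adjusting it in a collar, we obtain a function $N\to I$ without critical points that equals $\theta\circ h$ near $\partial N$. Outside $N$, the map $\theta\circ h$ has no critical points. The two maps glue to a submersion $X\to\R/\Z$, which is a fiber bundle because $X$ is compact.
\end{proof}

\subsection{Cohomology of the conjugate variety}
Put $G=\pi_1(Z^\sigma)$, and let $c\in G$ be a generator of the image of $\pi_1(F^\sigma)$. It has order three.

\begin{proposition}\label{prop:not}
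No connected finite \'etale cover of $X^\sigma$ is homotopy equivalent to a closed manifold that fibers over the circle.
\end{proposition}

\begin{proof}
Such a cover $X'$ corresponds to a subgroup $\Pi\subset G\times\pi_1(E^\sigma)$ of finite index, and it is pulled back from a cover $B'\to B^\sigma$. By Corollary~\ref{cor:residual}, we have $c\in\Pi$. So the preimage of $F^\sigma\times E^\sigma$ in $B'$ has a component $F^\sigma\times E'$, where $E'\to E^\sigma$ is a finite \'etale cover. Let $\Delta'\subset E'$ be the preimage of $\Delta^\sigma$.

Let $W=\F_4[G]$ be the regular representation, with $\Pi$ acting through its projection to $G$. Let $\xi\colon\Pi\to\Z$ be any homomorphism, and put $K=\F_4((t))$ and $V=W((t))_\xi$. By Lemma~\ref{lem:Novikov}, it is enough to show that $H^*(X',V)\neq0$.

Since $c$ has order three, $\xi(c)=0$, and $V$ is the direct sum of three nonzero eigenspaces of $c$. The group $\pi_1(E')$ acts on $V$ by powers of $t$, hence by scalars in $K$. So the restriction of $V$ to $F^\sigma\times E'$ has a direct summand $\chi\boxtimes\nu$ of rank one over $K$, where $\chi$ is a nontrivial character of $\langle c\rangle$. By the choice of $\eta$, we may view $\chi$ as a character of order three of $\operatorname{Gal}(\widetilde F^\sigma/F^\sigma)$.

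Now apply \eqref{eq:key} on the cover $B'$, together with Lemma~\ref{lem:CK}\ref{item:summand} and the K\"unneth formula. Up to a shift of degree, $H^*(X',V)$ has the direct summand
\[
H^*(F^\sigma,K)\otimes_KH^*_c(E'\setminus\Delta',\kappa\otimes\nu).
\]
The first factor is nonzero. The second has Euler characteristic $-|\Delta'|\neq0$. Hence $H^*(X',V)\neq0$.
\end{proof}

Local systems of finite rank do not see this obstruction.

\begin{proposition}\label{prop:exact}
Let $k$ be a field, let $V$ be a semisimple $k$-local system of finite rank on $X^\sigma$, and let $\alpha\in H^1(E^\sigma,k)$ be nonzero. Then $(H^*(X^\sigma,V),\wedge(h^\sigma)^*\alpha)$ is exact.
\end{proposition}

\begin{proof}
We may assume that $V$ is a simple representation of $G\times\pi_1(E^\sigma)$. By Corollary~\ref{cor:residual}, $c$ acts trivially, so $\iota^*V$ is pulled back from $E^\sigma$. By Lemma~\ref{lem:CK}\ref{item:acyclic}, the last summand of \eqref{eq:key} has no cohomology. Hence, as a module over $H^*(E^\sigma,k)$, the cohomology $H^*(X^\sigma,V)$ is a direct sum of shifts of the modules $H^*(S\times E^\sigma,V)$ with $S=Z^\sigma$ or $S=F^\sigma$.

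Suppose that some $g\in\pi_1(E^\sigma)$ acts nontrivially on $V$. As $g$ is central, $1-g$ is invertible by Schur's lemma. Then $V$ has no cohomology on the fibers of $S\times E^\sigma\to S$, and all these modules vanish. Otherwise, $V$ is pulled back from $Z^\sigma$, and
\[
H^*(S\times E^\sigma,V)\cong H^*(S,V)\otimes_kH^*(E^\sigma,k).
\]
This is a free module over the exterior algebra $H^*(E^\sigma,k)$, so multiplication by $\alpha$ is exact on it.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $n=5$, take the variety $X$ of Section~\ref{sec:construction}. Item \ref{item:fibers} is Proposition~\ref{prop:fibers}, and item \ref{item:exact} is Proposition~\ref{prop:exact}. By Tischler's theorem \cite{T}, a closed manifold with a closed real one-form without zeros fibers over the circle. So item \ref{item:not} follows from Proposition~\ref{prop:not}.

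For $n>5$, take $X\times\bP^{n-5}$, which again fibers over the circle. The product with $\bP^{n-5}$ leaves fundamental groups unchanged, and it replaces the cohomology of every local system by a direct sum of shifted copies. So the proofs of Propositions~\ref{prop:not} and~\ref{prop:exact} apply to $X^\sigma\times\bP^{n-5}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:six}]
By GAGA, $(1^{\rm hol})$ and $(2^{\rm hol})$ are statements about algebraic morphisms and algebraic one-forms, so they are invariant under conjugation. Property $(3^{\rm top})$ is invariant by Proposition~\ref{prop:three}, and it is equivalent to $(3^{\rm hol})$ by \cite[Theorem~1]{CKSW}. In dimension at most three, $(1^{\rm top})$ and $(2^{\rm top})$ are equivalent to $(2^{\rm hol})$ by \cite{S,HS}. In dimension at least five they are not invariant, by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
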